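\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\swapnumbers
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\numberwithin{equation}{section}

\newcommand{\rem}{\medskip\noindent\textit{Remark: }}
\newcommand{\Qm}{\mathbb Q}
\newcommand{\Zm}{\mathbb Z}
\newcommand{\Fm}{\mathbb F}
\newcommand{\Am}{\mathbb A}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\OC}{\mathcal O}
\newcommand{\HC}{\mathcal H}
\newcommand{\FC}{\mathcal F}
\newcommand{\EC}{\mathcal E}
\newcommand{\MC}{\mathcal M}
\newcommand{\SC}{\mathcal S}
\newcommand{\UC}{\mathcal U}
\newcommand{\nf}{\mathfrak n}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fl}{\mathrm{Fl}}
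\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}^1_F}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\HT}{\pi_{\mathrm{HT}}}
\newcommand{\Art}{\mathrm{Art}}
\newcommand{\bas}{\mathrm{bas}}

\begin{document}

\title[Tate classes and Newton strata]{On Tate classes and Newton strata
of Shimura varieties of Hodge type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Xiao and Zhu proposed that, for a general Satake parameter, the Tate classes in the middle
cohomology of the special fibre of a Shimura variety all come from the basic locus. We prove this
for every Shimura variety of Hodge type, proper or not, at an odd prime of hyperspecial level,
together with an integral version. More generally we attach to each eigenvalue of Frobenius a closed
union of Newton strata which supports its generalised eigenspace. Both statements follow from a
congruence relation on the complement of such a union, in which only some factors of the Hecke
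polynomial appear. No trace formula is used.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{XZ}, L.~Xiao and X.~Zhu study the Tate conjecture for the geometric special fibre $X$, at
a prime $p$ of good reduction, of a Shimura variety of Hodge type of dimension $d$. They determine
when the basic locus $X^{\bas}$ has dimension $d/2$. They then show that the classes of its
irreducible components are independent on the part where the Satake parameter at $p$ is general
enough. Their proof that these classes exhaust the Tate classes of that part requires
\begin{itemize}
\item a stronger condition on the Satake parameter, which rules out accidental Tate classes, and
\item a comparison of automorphic multiplicities between two inner forms, which they carry out for
the simple Shimura varieties of Kottwitz.
\end{itemize}
Quaternionic and some unitary varieties had been treated in \cite{TX} and \cite{HTX}, also by
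comparing multiplicities, and statements modulo $\ell$ for certain unitary groups occur in
\cite{LTXZZ}.

The first requirement cannot be avoided. On the square of a modular curve the basic locus is finite,
and yet the diagonal gives a Tate class in $H^1_f\otimes (H^1_f)^\vee$ for each cusp form $f$. The
purpose of this paper is to remove the second one.

Let $q=p^f$, where the group splits over the unramified extension of $\Qm_p$ of degree $f$, and let
$\Phi$ be the geometric $q$-Frobenius. Let $\Omega$ be the Weyl orbit of minuscule cocharacters
defined by the Shimura datum, and let $N\nu$ be the sum of the $f$ Frobenius translates of
$\nu\in\Omega$. The Hecke polynomial is
\[
\prod_{\nu\in\Omega}\bigl(\Phi-q^{d/2}e^{N\nu}\bigr),
\]
where $e^{N\nu}$ is the function $s\mapsto s(N\nu)$ on Satake parameters. We assume that $p$ is odd
and that $\ell\ne p$.

\medskip

\noindent\textbf{Theorem A.}
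\textit{Let $s$ be a Satake parameter such that $s(N\nu)$ is not a root of unity whenever $N\nu$ is
not central. Then every Tate class in $H^d(X,\Qlb)_s$ is a linear combination of classes of
$d/2$-dimensional components of $X^{\bas}$. The same holds for every generalised eigenvector of
$q^{-d/2}\Phi$ in $H^d(X,\Qlb)_s$ whose eigenvalue is a root of unity.}

\medskip

Each $\nu\in\Omega$ determines a Newton stratum $X^{b_\nu}$, which is the basic one exactly when
$N\nu$ is central. Theorem A comes from the case $Y=X^{\bas}$ of the next statement, which carries
no hypothesis on the Satake parameter.

\medskip

\noindent\textbf{Theorem B.}
\textit{Let $Y\subset X$ be a union of closed Newton strata $X^{\le b}$. Then the operator
\[
\#G(\Fm_p)\cdot\prod_{\nu\,:\,X^{b_\nu}\not\subset Y}\bigl(\Phi-q^{d/2}e^{N\nu}\bigr)
\]
sends the integral $\ell$-adic cohomology of $X$, in every degree, into classes supported on $Y$.}

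\rem for $Y=\emptyset$ one recovers, up to the constant, the congruence relation of Blasius and
Rogawski, for which see \cite{Wed}, \cite{Wu} and \cite{DHKZ}. The special role of the central
factors is already visible for $U(n-1,1)$ in \cite{BW}.

\medskip

Theorem B has further consequences.
\begin{itemize}
\item Every generalised eigenspace of $\Phi$ is supported in an explicit codimension, cf.\
Proposition \ref{prop-coniveau}. This is a statement of the kind predicted by the generalised Tate
conjecture, and Theorem A is the case of codimension $d/2$.
\item If $\ell\nmid\#G(\Fm_p)$ and the eigenvalue avoids the non-central factors modulo $\ell$,
then the corresponding part of the integral middle cohomology is torsion free and algebraic, cf.\
Theorem \ref{theo-integral}.
\item If $X$ is proper, the classes of Theorem A are detected by intersection numbers with the
components of $X^{\bas}$. Modulo $\ell$ this gives an embedding into automorphic forms on a definite
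inner form, cf.\ Corollary \ref{coro-JL}.
\end{itemize}
We do not prove the full Tate conjecture for $X$: accidental Tate classes, and Tate classes outside
the middle degree, are not reached.

Localising the cohomology so that a union of Newton strata no longer contributes is the technique of
\cite{Boy} and \cite{CS}, where it is applied to the small strata. Here it is applied to the large
ones, and the localisation also involves Frobenius. We transport the question to the flag variety by
means of the Igusa stack of \cite{Zha} and \cite{DHKZ}, recalled in \S\ref{sec-igusa}. There we
filter the Jacquet module of the cohomology by Bruhat cells, as is done for coherent cohomology in
\cite{BP}. Each cell is responsible for one factor of the Hecke polynomial, cf.\ \S\ref{sec-cells}.
That computation is a form, for constant terms and a minuscule cocharacter, of the filtered
eigensheaf property of geometric Eisenstein series, due to Hamann \cite{Ham} after Braverman and
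Gaitsgory. The closest results known to us are those of Hamann and Lee \cite{HL}, who decompose the
cohomology of certain PEL varieties according to Newton strata at parameters of Langlands--Shahidi
type, and the spectral description of the cohomology by Yang and Zhu \cite{YZ}. We need neither a
vanishing theorem nor a local Langlands correspondence.

\tableofcontents

\section{Geometry of the special fibre and of the flag variety}

Let $(\mathsf G,\mathsf X)$ be a Shimura datum of Hodge type, with reflex field $\mathsf E$ and
Hodge cocharacter $\mu$. Let $p$ be an odd prime such that $G=\mathsf G_{\Qm_p}$ is unramified. We
fix a reductive model of $G$ over $\Zm_p$ and put $K_p=G(\Zm_p)$. We also fix a neat level
$K^p\subset\mathsf G(\Am_f^p)$ and a place $v\mid p$ of $\mathsf E$.

\begin{nota}
We write
\begin{itemize}
\item $B=TU$ for a Borel subgroup of $G$ over $\Zm_p$, and $A\subset T$ for the maximal split torus;
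\item $W_0$ for the relative Weyl group, and $\rho$ for the half sum of the positive absolute roots;
\item $F/\Qm_p$ for an unramified extension of degree $f$ which splits $T$, and $q=p^f$; the field
$F$ contains $\mathsf E_v$;
\item $N\nu=\nu+\sigma\nu+\dots+\sigma^{f-1}\nu\in X_*(A)$ for $\nu\in X_*(T)$, where $\sigma$ is the
Frobenius;
\item $\Art:F^\times\simeq W_F^{ab}$ for the reciprocity map, normalised so that uniformisers go to
geometric Frobenius elements, and $\Phi\in W_F$ for a lift of $\Art(p)$;
\item $C$ for the completion of an algebraic closure of $F$, and $n_0=\#G(\Fm_p)$.
\end{itemize}
\end{nota}

Let $X$ be the geometric special fibre at $v$ of the smooth model of $\Sh_{K^pK_p}$ constructed in
\cite{Kis}, and let $d$ be its dimension. Its Newton strata $X^b$ are indexed by a finite partially
ordered subset $B_\mu$ of Kottwitz's set $B(G)$. The smallest element of $B_\mu$ is the basic one.

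\begin{defi}
A subset $\Sigma\subset B_\mu$ is \emph{saturated} if $b'\le b$ and $b\in\Sigma$ imply
$b'\in\Sigma$. The union $X^\Sigma$ of the corresponding strata is then closed.
\end{defi}

\begin{theo}[\cite{Hamacher}, \cite{CZ}]\label{theo-dim}
Let $b\in B_\mu$ have dominant Newton point $\nu_b$ and defect $\mathrm{def}(b)\ge0$. Then
\[
\dim X^{\le b}\le \frac d2+\langle\rho,\nu_b\rangle-\frac{\mathrm{def}(b)}2 .
\]
In particular $\dim X^{\bas}\le d/2$.
\end{theo}

The rest of this section is local, and makes sense for any unramified group with a conjugacy class
of minuscule cocharacters. We use the language of \cite{FS}, and all $v$-stacks live over
$\overline\Fm_p$. For an algebraic group $H/\Qm_p$, let $\Bun_H$ be the stack of $H$-bundles on the
Fargues--Fontaine curve. Recall that $\Div=[\mathrm{Spd}\,C/W_F]$.

Let $\Fl\to\Div$ be the space of modifications of the trivial $G$-bundle of the minuscule type that
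receives the Hodge--Tate period map. Its geometric fibre $\Fl_C$ is a flag variety of $G$ of
dimension $d$. Taking the modified bundle defines
\[
\BL:[\Fl/G(\Qm_p)]\longrightarrow\Bun_G .
\]
A saturated set $\Sigma$ defines an open substack $\Bun_G^\Sigma$, by semicontinuity of the Newton
point and local constancy of the Kottwitz invariant, cf.\ \cite[III.2]{FS}. We write $\Fl^\Sigma$ for
its inverse image. It is open in $\Fl$ and stable under $G(\Qm_p)$.

\begin{nota}\label{nota-cells}
The $T$-fixed points of $\Fl$ are induced by modifications of the trivial $T$-bundle. We label them
$x_\nu$, where $\nu$ is the cocharacter of the modification, with the universal sign convention for
which the weights of $T$ on the tangent space at $x_\nu$ are the roots $\beta$ with
$\langle\beta,\nu\rangle=1$. Thus $\nu$ runs through the absolute Weyl orbit $\Omega$ of $\mu$ or of
$\mu^{-1}$, according to the normalisation of $\mu$. We write
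\begin{itemize}
\item $O_\nu$ for the $B$-orbit of $x_\nu$, an affine space of dimension
\[
m_\nu=\#\{\beta>0:\langle\beta,\nu\rangle=1\}=\frac d2+\langle\rho,\nu\rangle;
\]
\item $b_\nu\in B_\mu$ for the class of $\BL(x_\nu)$;
\item $c_\nu=\dfrac d2-\dfrac1f\langle\rho,(N\nu)^+\rangle$, where $(N\nu)^+$ is the dominant
conjugate of $N\nu$.
\end{itemize}
\end{nota}

\rem the Newton point of $b_\nu$ is conjugate to $\pm N\nu/f$. Hence $b_\nu$ is basic if and only if
$N\nu$ is central, and Theorem \ref{theo-dim} gives
\begin{equation}\label{eq-codim}
\mathrm{codim}\,X^{\le b_\nu}\ge c_\nu .
\end{equation}
The elements of $W_0$ lift to $G(\Qm_p)$, so $b_{w\nu}=b_\nu$ for $w\in W_0$.

\begin{lemm}\label{lem-contract}
If $\Sigma$ is saturated and $b_\nu\in\Sigma$, then $O_\nu\subset\Fl^\Sigma$.
\end{lemm}

\begin{proof}
We may work over $C$. The cell $O_\nu$ has coordinates $z_\beta$ centred at $x_\nu$, indexed by the
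positive roots $\beta$ with $\langle\beta,\nu\rangle=1$. Choose $\lambda\in X_*(A)$ strictly
dominant. Then $t=\lambda(p)\in G(\Qm_p)$ multiplies $z_\beta$ by
$p^{\langle\beta,\lambda\rangle}$. The open set $\Fl^\Sigma$ contains $x_\nu$, hence a small
polydisc of $O_\nu$ around it. Any point of $O_\nu$ is moved into that polydisc by a power of $t$,
and $\Fl^\Sigma$ is stable under $t^{-1}$.
\end{proof}

\section{Spherical vectors and Hecke polynomials}

Let $\ell\ne p$ be a prime. Let $\OC$ be the ring of integers of a finite extension of $\Qm_\ell$
containing a fixed square root of $p$. Let $\varpi$ be a uniformiser and $k$ the residue field. Until
the end of \S\ref{sec-cells}, $\Lambda$ denotes one of the rings $\OC/\varpi^n$.

\begin{nota}
Let $\HC$ be the Hecke algebra of $(G(\Qm_p),K_p)$ over $\OC$, and $\delta$ the modulus character of
$B(\Qm_p)$. The Satake transform $Sh(t)=\delta^{1/2}(t)\int_{U(\Qm_p)}h(tu)\,du$ identifies $\HC$
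with $\OC[X_*(A)]^{W_0}$. We write $e^\lambda$ for the basis element attached to
$\lambda\in X_*(A)$. A \emph{Satake parameter} is a character $s$ of $X_*(A)$, taken up to $W_0$.
\end{nota}

For a smooth $\Lambda$-representation $V$ of $B(\Qm_p)$, let $V_U$ be the module of coinvariants
under $U(\Qm_p)$. This is an exact functor, because $U(\Qm_p)$ is an increasing union of pro-$p$
groups. We let $e^\lambda$ act on $V_U$ by
\begin{equation}\label{eq-theta}
\delta^{-1/2}(\lambda(p))\,\lambda(p)=p^{\langle\rho,\lambda\rangle}\lambda(p).
\end{equation}
The following lemma is classical over $\mathbb C$. We recall the proof, since $\ell$ may divide
$n_0$.

\begin{lemm}\label{lem-spherical}
Let $V$ be a smooth $\Lambda$-representation of $G(\Qm_p)$. The projection $V^{K_p}\to V_U$ is
injective and $\HC$-linear.
\end{lemm}

\begin{proof}
Let $x\in V^{K_p}$ have image $\bar x$. By the Iwasawa decomposition, the image of $hx$ is
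\[
\sum_{\lambda\in X_*(A)}\Bigl(\int h(\lambda(p)u)\,du\Bigr)\lambda(p)\bar x .
\]
In view of \eqref{eq-theta} this is the action of $Sh$ on $\bar x$.

Let $I\subset K_p$ be the Iwahori subgroup attached to $B$, and let $U_0=U(\Zm_p)$. For $\lambda$
dominant and $t=\lambda(p)$ we have
\[
[ItI]\,x=t\sum_{u\in t^{-1}U_0t/U_0}ux .
\]
Suppose that $\bar x=0$. Then the average of $x$ over any large compact open subgroup of $U(\Qm_p)$
vanishes, so $[ItI]x=0$ for $\lambda$ dominant enough. But $[ItI]$ is invertible in the
Iwahori--Hecke algebra over $\Zm[1/p]$, by the braid and quadratic relations. Hence $x=0$.
\end{proof}

\begin{defi}
For a saturated set $\Sigma$, put
\[
Q_\Sigma=\prod_{\nu\in\Omega,\ b_\nu\notin\Sigma}\bigl(\Phi-q^{d/2}e^{N\nu}\bigr).
\]
The index set is stable under $W_0$, so $Q_\Sigma$ belongs to the polynomial ring $\HC[\Phi]$. When
$\Sigma$ consists of the basic element we write $Q_{\bas}$. The product is then over the $\nu$ for
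which $N\nu$ is not central.
\end{defi}

\rem for a unitary group of signature $(a,b)$ at an inert prime, $\Omega$ is the set of subsets of
$\{1,\dots,a+b\}$ with $a$ elements. The factors missing from $Q_{\bas}$ correspond to the subsets
stable under $i\mapsto a+b+1-i$. Such subsets exist exactly when $d=ab$ is even.

\section{Reminders on the Igusa sheaf, after \cite{DHKZ}}\label{sec-igusa}

For an open subgroup $K'_p\subset K_p$, let $\SC_{K'_p}$ be the locus of good reduction in the adic
space of $\Sh_{K^pK'_p}$ over $C$. It is quasi-compact. Let $\SC_\infty$ be the limit of these
spaces. It carries the Hodge--Tate period map $\HT:\SC_\infty\to\Fl_C$ and a specialisation map
$\mathrm{sp}$ to $X$.

The existence of good toroidal compactifications gives
\[
H^i(\Sh_{K^pK'_p,C},\Lambda)=H^i(\SC_{K'_p},\Lambda),\qquad
H^i(\SC_{K_p},\Lambda)=H^i(X,\Lambda),
\]
cf.\ \cite{MP} and \cite{LS}. In this way $\HC[\Phi]$ acts on $H^i(X,\Lambda)$, with $\Phi$ acting as
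the geometric $q$-Frobenius.

For $\FC\in D_{\text{\'et}}(\Bun_G,\Lambda)$, the complex $\BL^*\FC$ lives on $[\Fl/G(\Qm_p)]$, which
lies over $\Div$. The groups $H^i(\Fl_C,\BL^*\FC)$ are therefore smooth representations of
$G(\Qm_p)$ with a commuting action of $W_F$.

\begin{theo}[\cite{DHKZ}]\label{theo-igusa}
There exists $\FC_{\mathrm{Ig}}\in D_{\text{\'et}}(\Bun_G,\Lambda)$, with an identification
$R{\HT}_*\Lambda=\BL^*\FC_{\mathrm{Ig}}$ on $\Fl_C$, such that the resulting isomorphisms
\[
H^i(\SC_\infty,\Lambda)\simeq H^i(\Fl_C,\BL^*\FC_{\mathrm{Ig}})
\]
are equivariant for $G(\Qm_p)\times W_F$. Moreover, if $y$ is a point of rank one of $\SC_\infty$
and $\mathrm{sp}(y)\in X^b$, then $\BL(\HT(y))$ has class $b$.
\end{theo}

\rem in \textit{loc.\ cit.}\ $\FC_{\mathrm{Ig}}$ is the direct image of the constant sheaf on the
Igusa stack. The right hand side is written there as the stalk, at the trivial bundle, of the Hecke
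operator $T_\mu$ applied to $\FC_{\mathrm{Ig}}[-d](-d/2)$. The shift and the twist cancel those in
the definition of $T_\mu$. For the last assertion see also \cite{CS}.

\medskip

We shall use relative homology, cf.\ \cite[VII.3]{FS}. For a cohomologically smooth morphism $g$ of
Artin $v$-stacks, the functor $g^*$ on $D_{\text{\'et}}$ has a left adjoint $g_\natural$. It is
compatible with composition and commutes with base change. Three cases will occur.
\begin{itemize}
\item[(i)] If $g$ is $v$-locally an affine space of dimension $m$, then $g_\natural$ is $Rg_![2m]$
twisted by the inverse of the local system $R^{2m}g_!\Lambda$, and $g_\natural g^*\simeq\mathrm{id}$.
\item[(ii)] If $g$ is $[S/B(\Qm_p)]\to[S/T(\Qm_p)]$, for the trivial action on $S$, then
$g_\natural$ takes coinvariants under $U(\Qm_p)$.
\item[(iii)] The projection $\mathfrak q:\Bun_B\to\Bun_T$ is cohomologically smooth, cf.\
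\cite[\S4]{ALB}, \cite{Ham} and \cite{HHS}.
\end{itemize}

\section{Cohomology of the Bruhat cells}\label{sec-cells}

In this section $G$ is any unramified group with a minuscule conjugacy class, and $\FC$ is any object
of $D_{\text{\'et}}(\Bun_G,\Lambda)$. We fix $\nu\in\Omega$ and put
\[
\MC=[O_\nu/B(\Qm_p)],\qquad \MC_T=[\Div/T(\Qm_p)] .
\]

The cell $O_\nu$ is the intersection of $\Fl$ with the semi-infinite orbit through $x_\nu$ in the
affine Grassmannian, cf.\ \cite[VI.3]{FS}. Consequently $\MC$ classifies a point $D$ of $\Div$
together with a modification $\EC_0\dashrightarrow\EC$ of $B$-bundles at $D$ such that
\begin{itemize}
\item $\EC_0$ is pro-\'etale locally trivial;
\item the induced modification of $G$-bundles has the given minuscule type;
\item the induced modification of $T$-bundles has the type of $x_\nu$.
\end{itemize}
In the same way $\MC_T$ classifies the modifications of that type of a locally trivial $T$-bundle.
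Let $a:\MC\to\MC_T$ be the projection. Taking the modified bundle defines
\[
\beta:\MC\to\Bun_B,\qquad \beta_T:\MC_T\to\Bun_T .
\]
We have $\mathfrak q\circ\beta=\beta_T\circ a$. The restriction of $\BL$ to $\MC$ is
$\mathfrak p\circ\beta$, where $\mathfrak p:\Bun_B\to\Bun_G$ is the natural map.

\begin{lemm}\label{lem-affine}
The morphism $c=(a,\beta):\MC\to\MC_T\times_{\Bun_T}\Bun_B$ is, $v$-locally on its target, an affine
space.
\end{lemm}

\begin{proof}
A point of the target consists of $D$, a $B$-bundle $\EC$, and a modification at $D$ from a locally
trivial $T$-bundle $\EC_{0,T}$ to the $T$-bundle induced by $\EC$. Working locally, we trivialise
$\EC$ on the completion along $D$.

Consider the modifications $\EC_0$ of $\EC$ which induce $\EC_{0,T}$ and have the required type as
modifications of $G$-bundles. By Beauville--Laszlo gluing they form the intersection of a
semi-infinite orbit with the minuscule Schubert variety of the opposite type. This is again a Bruhat
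cell in a flag variety, hence an affine space.

It remains to see that each such $\EC_0$ is pro-\'etale locally trivial. Once $\EC_{0,T}$ is
trivialised, $\EC_0$ comes from a $U$-bundle. The group $U$ is an iterated extension of copies of
$\mathbb G_a$ over $\Qm_p$. Every class in $H^1$ of the structure sheaf of the relative curve
vanishes pro-\'etale locally on the base, by \cite[Proposition II.2.5]{FS}. The claim follows.
\end{proof}

\begin{lemm}\label{lem-torus}
There is a sign $\epsilon$, independent of $G$, $F$, $\nu$ and $\Lambda$, with the following
property. For every $\mathcal G\in D_{\text{\'et}}(\Bun_T,\Lambda)$, the element $\Phi$ acts on the
cohomology of $\beta_T^*\mathcal G$ as $(N\nu)(p)^\epsilon\in T(\Qm_p)$ does.
\end{lemm}

\begin{proof}
The map $\beta_T$ lands in one connected component of $\Bun_T$, which is isomorphic to
$[*/T(\Qm_p)]$. The modification it classifies is obtained from the line bundle $\OC(\pm D)$ on the
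curve for $F$, by pushing out along
\[
\mathrm{Nm}_{F/\Qm_p}\circ\nu:\mathrm{Res}_{F/\Qm_p}\mathbb G_m\longrightarrow T .
\]
The $F^\times$-torsor over $\Div$ of isomorphisms $\OC(D)\simeq\OC(1)$ is the Lubin--Tate torsor,
cf.\ \cite[II.2]{FS}. By Lubin--Tate theory it is given by $\Art^{-1}$ or by its inverse, according
to conventions. Thus $\beta_T$ is induced by the homomorphism
\[
T(\Qm_p)\times W_F\longrightarrow T(\Qm_p),\qquad
(t,w)\longmapsto t\cdot\mathrm{Nm}_{F/\Qm_p}\bigl(\nu(\Art^{-1}w)\bigr)^\epsilon ,
\]
for a universal sign $\epsilon$. Finally $\Art^{-1}\Phi=p$ and
$\mathrm{Nm}_{F/\Qm_p}(\nu(p))=(N\nu)(p)$.
\end{proof}

\begin{prop}\label{prop-cell}
For every $i$, we have $\Phi=q^{d/2}e^{N\nu}$ on $H^i_c(O_{\nu,C},\BL^*\FC)_U$.
\end{prop}

\begin{proof}
Let $\mathrm{pr}_1$ and $\mathrm{pr}_2$ be the two projections of $\MC_T\times_{\Bun_T}\Bun_B$.
Lemma \ref{lem-affine} gives $c_\natural c^*\simeq\mathrm{id}$. Together with base change for
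$\mathfrak q_\natural$, this yields
\[
a_\natural\BL^*\FC
=\mathrm{pr}_{1\natural}\,c_\natural c^*\,\mathrm{pr}_2^*\,\mathfrak p^*\FC
\simeq\mathrm{pr}_{1\natural}\,\mathrm{pr}_2^*\,\mathfrak p^*\FC
\simeq\beta_T^*\bigl(\mathfrak q_\natural\mathfrak p^*\FC\bigr).
\]
So Lemma \ref{lem-torus} applies to $a_\natural\BL^*\FC$.

On the other hand $a$ factors through $[\Div/B(\Qm_p)]$. Put $m=m_\nu$. By (i) and (ii) of
\S\ref{sec-igusa}, the cohomology of $a_\natural\BL^*\FC$ in degree $i-2m$ is
\[
H^i_c(O_{\nu,C},\BL^*\FC)_U\otimes H^{2m}_c(O_{\nu,C},\Lambda)^{\otimes-1}.
\]
On $H^{2m}_c(O_{\nu,C},\Lambda)$ the group $B(\Qm_p)$ acts trivially and $\Phi$ acts by $q^m$. Hence
\begin{equation}\label{eq-eps}
\Phi=q^{m_\nu}(N\nu)(p)^\epsilon\qquad\text{on }H^i_c(O_{\nu,C},\BL^*\FC)_U .
\end{equation}

The sign can be read off from one example. Take $G=GL_2$, $F=\Qm_p$ and $\Fl_C=\Pm^1$, with
coefficients in which $p^2\ne1$. Let $\FC$ be the extension by zero of the constant sheaf on the
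semistable locus. Then $\BL^*\FC$ is the extension by zero of the constant sheaf on
$\Pm^1\setminus\Pm^1(\Qm_p)$. For the open cell we have $m_\nu=1$ and
\[
H^1_c(O_{\nu,C},\BL^*\FC)=C_c^\infty(U(\Qm_p),\Lambda),
\]
with trivial action of $W_F$. Integration identifies the coinvariants with the character $\delta$,
and $\delta(\nu(p))=p^{-1}$. So \eqref{eq-eps} reads $1=p^{1-\epsilon}$, and $\epsilon=1$.

To conclude, recall that $m_\nu=d/2+\langle\rho,\nu\rangle$. By \eqref{eq-theta}, $e^{N\nu}$ acts as
$q^{\langle\rho,\nu\rangle}(N\nu)(p)$.
\end{proof}

\begin{coro}\label{coro-local}
Let $\Sigma$ be saturated, and suppose that the restriction of $\FC$ to $\Bun_G^\Sigma$ is zero. Then
$Q_\Sigma$ annihilates $H^i(\Fl_C,\BL^*\FC)^{K_p}$ for every $i$.
\end{coro}

\begin{proof}
Put $V=H^i(\Fl_C,\BL^*\FC)$. The Bruhat stratification is stable under $B(\Qm_p)\times W_F$. By the
excision sequences and the exactness of coinvariants, $V_U$ has a finite filtration indexed by
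$\Omega$ and stable under $T(\Qm_p)\times W_F$. Its graded piece of index $\nu$ is a subquotient of
$H^i_c(O_{\nu,C},\BL^*\FC)_U$.

If $b_\nu\in\Sigma$, this piece is zero by Lemma \ref{lem-contract}. Otherwise it is killed by
$\Phi-q^{d/2}e^{N\nu}$, by Proposition \ref{prop-cell}. These operators commute, so their product
$Q_\Sigma$ kills $V_U$. By Lemma \ref{lem-spherical} it kills $V^{K_p}$.
\end{proof}

\section{Support of the cohomology classes}

We return to the Shimura variety. A class in $H^i(X)$ is \emph{supported on} a closed subset $Y$ if it
restricts to zero on $X\setminus Y$, that is, if it comes from $H^i_Y(X)$. The following is
Theorem B.

\begin{theo}\label{theo-support}
Let $\Lambda$ be $\OC/\varpi^n$, $\OC$ or $\Qlb$, and let $\Sigma$ be saturated. For every
$x\in H^i(X,\Lambda)$, the class $n_0Q_\Sigma x$ is supported on $X^\Sigma$.
\end{theo}

\begin{proof}
The cohomology groups of $X$ and of $X\setminus X^\Sigma$ modulo $\varpi^n$ are finite. We may
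therefore pass to the limit, and it is enough to treat $\Lambda=\OC/\varpi^n$.

For $K'_p\subset K_p$, let $\UC_{K'_p}\subset\SC_{K'_p}$ be the inverse image of
$X\setminus X^\Sigma$ under specialisation. It is open and quasi-compact. Let $\UC_\infty$ be the
limit. Since the integral model is smooth, \cite[\S3.5]{Hub} gives
\[
H^i(\UC_{K_p},\Lambda)=H^i(X\setminus X^\Sigma,\Lambda),
\]
compatibly with restriction from $X$.

We claim that $\HT(\UC_\infty)$ does not meet $\Fl^\Sigma$. For points of rank one this is the last
assertion of Theorem \ref{theo-igusa}. Every point of the open set $\UC_\infty$ is a specialisation
of a point of rank one of $\UC_\infty$, and the complement of $\Fl^\Sigma$ is closed. The claim
follows.

Let $j$ be the inclusion of $\Bun_G^\Sigma$, and let $\FC$ be the cone of
$j_!j^*\FC_{\mathrm{Ig}}\to\FC_{\mathrm{Ig}}$. Theorem \ref{theo-igusa} gives an exact sequence of
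representations of $G(\Qm_p)\times W_F$,
\[
H^i(\Fl_C,\BL^*j_!j^*\FC_{\mathrm{Ig}})\longrightarrow H^i(\SC_\infty,\Lambda)
\longrightarrow H^i(\Fl_C,\BL^*\FC).
\]
Pullback from $H^i(X,\Lambda)$ to $H^i(\SC_\infty,\Lambda)^{K_p}$ commutes with $\HC[\Phi]$. By
Corollary \ref{coro-local}, the pullback of $Q_\Sigma x$ maps to zero in the third group. So it comes
from the first one.

Now the complex $\BL^*j_!j^*\FC_{\mathrm{Ig}}$ is an extension by zero from $\Fl^\Sigma$. By the
claim, its inverse image on $\UC_\infty$ vanishes. By adjunction the composite
\[
\BL^*j_!j^*\FC_{\mathrm{Ig}}\longrightarrow R{\HT}_*\Lambda\longrightarrow
R(\HT|_{\UC_\infty})_*\Lambda
\]
is zero. Hence $Q_\Sigma x$ vanishes on $\UC_\infty$, and therefore on $\UC_{K'_p}$ for some open
subgroup $K'_p$ of the kernel of $K_p\to G(\Fm_p)$. Taking the trace, we find that
$[K_p:K'_p]\,Q_\Sigma x$ vanishes on $\UC_{K_p}$. This index is $n_0$ times a power of $p$, and $p$
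is invertible in $\Lambda$.
\end{proof}

\begin{coro}\label{coro-dual}
Suppose that $X$ is proper and that $\Lambda$ is $k$ or $\Qlb$. Then $n_0Q_\Sigma$ kills the kernel
of $H^i(X,\Lambda)\to H^i(X^\Sigma,\Lambda)$.
\end{coro}

\begin{proof}
Let $x$ be in that kernel. It is orthogonal, for Poincar\'e duality, to every class supported on
$X^\Sigma$. By Theorem \ref{theo-support} it is killed by the transpose of $n_0Q_\Sigma$.
Transposition sends $\Phi$ to $q^d\Phi^{-1}$, and acts on $\HC$ through
$e^\lambda\mapsto e^{-\lambda}$. Now
\[
q^d\Phi^{-1}-q^{d/2}e^{-N\nu}=-q^{d/2}\Phi^{-1}e^{-N\nu}\bigl(\Phi-q^{d/2}e^{N\nu}\bigr).
\]
So the transpose of $Q_\Sigma$ is $Q_\Sigma$ times a unit of $\HC[\Phi^{\pm1}]$.
\end{proof}

\begin{nota}\label{nota-n}
Let $\Lambda=\Qlb$, or let $\Lambda$ be $k$ or $\OC$ and assume that $\ell\nmid n_0$. Let $s$ be a
Satake parameter and $\alpha$ a scalar, with values in $\Qlb$ in the first case and in $\overline k$
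in the second. They define a maximal ideal $\nf$ of $\HC[\Phi]\otimes\Lambda$, by
$e^\lambda\mapsto s(\lambda)$ and $\Phi\mapsto\alpha$. Put
\[
\Omega(\nf)=\{\nu\in\Omega:\ q^{d/2}s(N\nu)=\alpha\},\qquad
Y(\nf)=\bigcup_{\nu\in\Omega(\nf)}X^{\le b_\nu}.
\]
The localisation $H^i(X,\Lambda)_\nf$ is a direct summand of $H^i(X,\Lambda)$.
\end{nota}

\begin{prop}\label{prop-coniveau}
Every class in $H^i(X,\Lambda)_\nf$ is supported on $Y(\nf)$. The codimension of $Y(\nf)$ is at least
$c(\nf)=\min_{\nu\in\Omega(\nf)}c_\nu$. In particular $H^i(X,\Lambda)_\nf=0$ for $i<2c(\nf)$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the saturated set generated by the $b_\nu$ for $\nu\in\Omega(\nf)$. No factor of
$Q_\Sigma$ vanishes at $(s,\alpha)$. So $n_0Q_\Sigma$ is invertible on $H^i(X,\Lambda)_\nf$, and
Theorem \ref{theo-support} gives the first assertion. The second is \eqref{eq-codim}. The last
follows by purity, since $X$ is smooth.
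\end{proof}

\rem for a Hilbert modular variety of dimension $d$ and an inert prime, $\Omega$ is the set of subsets
of $\{1,\dots,d\}$. A subset with $r$ elements has $c_\nu=\min(r,d-r)$.

\medskip

Let $\mathrm{Irr}$ be the set of irreducible components of $X^{\bas}$ of dimension $d/2$. It may be
empty. Since $\dim X^{\bas}\le d/2$, we have, up to Tate twists,
\begin{equation}\label{eq-purity}
H^d_{X^{\bas}}(X,\Lambda)=\bigoplus_{Z\in\mathrm{Irr}}\Lambda\cdot[Z].
\end{equation}
If $X$ is proper, then also $H^d(X^{\bas},\Lambda)=\Lambda^{\mathrm{Irr}}$, and restriction to
$X^{\bas}$ sends a class $x$ to the family of the intersection numbers $x\cdot[Z]$.

Let $H^d(X,\Qlb)_s$ be the generalised eigenspace of $\HC$ for $s$. A \emph{Tate class} is a class
fixed by a power of $q^{-d/2}\Phi$. The next statement contains Theorem A.

\begin{theo}\label{theo-tate}
Suppose that $s(N\nu)$ is not a root of unity for any $\nu\in\Omega$ with $N\nu$ non-central. Let
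$\mathcal T_s\subset H^d(X,\Qlb)_s$ be the sum of the generalised eigenspaces of $q^{-d/2}\Phi$ whose
eigenvalues are roots of unity. Then
\begin{itemize}
\item[(i)] $\mathcal T_s$ is contained in the span of the classes $[Z]$, for $Z\in\mathrm{Irr}$;
\item[(ii)] $\Phi$ is semisimple on $\mathcal T_s$, which is exactly the space of Tate classes of
$H^d(X,\Qlb)_s$;
\item[(iii)] if $X$ is proper, every non-zero $x\in\mathcal T_s$ has $x\cdot[Z]\ne0$ for some
$Z\in\mathrm{Irr}$.
\end{itemize}
\end{theo}

\begin{proof}
Let $\zeta$ be a root of unity, and let $\nf$ be given by $(s,q^{d/2}\zeta)$. By hypothesis $N\nu$ is
central for every $\nu\in\Omega(\nf)$. Hence $Y(\nf)\subset X^{\bas}$, and (i) follows from
Proposition \ref{prop-coniveau} and \eqref{eq-purity}.

The finitely many components $Z$ are defined over a finite field. So a power of $q^{-d/2}\Phi$ fixes
all their classes, which gives (ii).

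Finally $Q_{\bas}$ is invertible on $\mathcal T_s$, so (iii) follows from Corollary \ref{coro-dual}.
\end{proof}

\begin{theo}\label{theo-integral}
Suppose that $\ell\nmid n_0$. Let $\nf$ be a maximal ideal of $\HC[\Phi]$ which contains $\varpi$ and
does not contain $Q_{\bas}$. Then $H^i(X,\OC)_\nf=0$ for $i<d$. The module $H^d(X,\OC)_\nf$ is
torsion free, and its elements are $\OC$-linear combinations of the classes $[Z]$, for
$Z\in\mathrm{Irr}$.
\end{theo}

\begin{proof}
The operator $n_0Q_{\bas}$ is invertible after localisation at $\nf$. By Theorem
\ref{theo-support}, the groups $H^i(X,\OC)_\nf$ and $H^i(X,k)_\nf$ are supported on $X^{\bas}$. By
purity they vanish for $i<d$, and \eqref{eq-purity} gives the last assertion. The $\varpi$-torsion of
$H^d(X,\OC)_\nf$ is a quotient of $H^{d-1}(X,k)_\nf$, which is zero.
\end{proof}

We now let the level $K^p$ vary. By the Rapoport--Zink uniformisation, cf.\ \cite[\S7.2]{XZ},
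\[
\mathrm{Irr}=\mathsf I(\Qm)\backslash\bigl(\mathrm{Irr}_p\times\mathsf G(\Am_f^p)/K^p\bigr).
\]
Here $\mathsf I$ is an inner form of $\mathsf G$ which is compact modulo centre at infinity, with
$\mathsf I(\Am_f^p)=\mathsf G(\Am_f^p)$. The set $\mathrm{Irr}_p$ consists of the components of
dimension $d/2$ of the basic affine Deligne--Lusztig variety. It is a finite union of orbits of
$\mathsf I(\Qm_p)$, with compact open stabilisers $J_1,\dots,J_r$.

\begin{coro}\label{coro-JL}
Suppose that the Shimura variety is proper, and let $\ell$ and $\nf$ be as in Theorem
\ref{theo-integral}. There is a $\mathsf G(\Am_f^p)$-equivariant injection
\[
\varinjlim_{K^p}H^d(X,k)_\nf\ \hookrightarrow\
\bigoplus_{h=1}^rC^\infty\bigl(\mathsf I(\Qm)\backslash\mathsf I(\Am_f)/J_h,\,k\bigr).
\]
\end{coro}

\begin{proof}
At each level, the map $x\mapsto(x\cdot[Z])_{Z\in\mathrm{Irr}}$ is injective on $H^d(X,k)_\nf$, by
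Corollary \ref{coro-dual}. For $K^p$ small enough, each component of the affine Deligne--Lusztig
variety maps birationally onto its image in $X^{\bas}$. The transition maps then have degree one on
the components, so pullback of classes corresponds to pullback of functions on $\mathrm{Irr}$. It
remains to pass to the limit.
\end{proof}

\rem the limit includes all levels at $\ell$. So every subrepresentation of the left hand side under
$\mathsf G(\Qm_\ell)$ also occurs in the mod $\ell$ automorphic forms on the definite group
$\mathsf I$.

\begin{thebibliography}{99}

\bibitem{ALB} J.~Ansch\"utz and A.-C.~Le Bras, \emph{Averaging functors in Fargues' program for
$GL_n$}, arXiv:2104.04701.

\bibitem{BP} G.~Boxer and V.~Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.

\bibitem{Boy} P.~Boyer, \emph{Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de
Kottwitz--Harris--Taylor}, J. Inst. Math. Jussieu 18 (2019).

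\bibitem{BW} O.~B\"ultel and T.~Wedhorn, \emph{Congruence relations for Shimura varieties associated
to some unitary groups}, J. Inst. Math. Jussieu 5 (2006).

\bibitem{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact
unitary Shimura varieties}, Ann. of Math. 186 (2017).

\bibitem{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim and M.~Zhang, \emph{Igusa stacks and the cohomology
of Shimura varieties}, arXiv:2408.01348.

\bibitem{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence},
arXiv:2102.13459.

\bibitem{Hamacher} P.~Hamacher, \emph{The almost product structure of Newton strata in the
deformation space of a Barsotti--Tate group with crystalline Tate tensors}, Math. Z. 287 (2017).

\bibitem{Ham} L.~Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's
averaging formula}, arXiv:2209.08175.

\bibitem{HHS} L.~Hamann, D.~Hansen and P.~Scholze, \emph{Geometric Eisenstein series I: finiteness
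theorems}, arXiv:2409.07363.

\bibitem{HL} L.~Hamann and S.~Y.~Lee, \emph{Torsion vanishing for some Shimura varieties},
arXiv:2309.08705.

\bibitem{HTX} D.~Helm, Y.~Tian and L.~Xiao, \emph{Tate cycles on some unitary Shimura varieties mod
$p$}, Algebra Number Theory 11 (2017).

\bibitem{Hub} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces},
Vieweg, 1996.

\bibitem{Kis} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math.
Soc. 23 (2010).

\bibitem{LS} K.-W.~Lan and B.~Stroh, \emph{Nearby cycles of automorphic \'etale sheaves}, I,
Compos. Math. 154 (2018); II, in \emph{Cohomology of arithmetic groups}, Springer, 2018.

\bibitem{LTXZZ} Y.~Liu, Y.~Tian, L.~Xiao, W.~Zhang and X.~Zhu, \emph{On the Beilinson--Bloch--Kato
conjecture for Rankin--Selberg motives}, Invent. Math. 228 (2022).

\bibitem{MP} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura
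varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem{TX} Y.~Tian and L.~Xiao, \emph{Tate cycles on some quaternionic Shimura varieties mod $p$},
Duke Math. J. 168 (2019).

\bibitem{Wed} T.~Wedhorn, \emph{Congruence relations on some Shimura varieties}, J. Reine Angew.
Math. 524 (2000).

\bibitem{Wu} Z.~Wu, \emph{$S=T$ for Shimura varieties and $p$-adic shtukas}, arXiv:2110.10350.

\bibitem{XZ} L.~Xiao and X.~Zhu, \emph{Cycles on Shimura varieties via geometric Satake},
arXiv:1707.05700.

\bibitem{YZ} X.~Yang and X.~Zhu, \emph{On the generic part of the cohomology of Shimura varieties of
abelian type}, arXiv:2505.04329.

\bibitem{CZ} C.~Zhang, \emph{Stratifications and foliations for good reductions of Shimura varieties
of Hodge type}, arXiv:1512.08102.

\bibitem{Zha} M.~Zhang, \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura
varieties}, arXiv:2309.05152.

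\end{thebibliography}

\end{document}
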